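# Rough Geometric Integration beyond the Young Regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop a theory of integration of differential forms along Hölder maps of any exponent, in any dimension. Every Hölder map is a limit of smooth maps along which the integrals of all smooth forms over all simplices converge. Below the exponent $1/2$, and up to an arbitrarily small loss of regularity, the possible limits are exactly the local operators which extend composition and obey Stokes' theorem.

**Contents.** 1. Introduction. 2. Preliminary notions. 3. Rough maps. 4. Existence of lifts. 5. Limits of smooth maps. 6. Application to random fields. 7. Proof of the approximation theorem. A. Symbolic index.

## 1 Introduction

In this work we give a meaning to
$$\int_\sigma X^*\omega ,$$
where $\sigma$ is a $k$-simplex in $\mathbb R^m$, $\omega$ is a smooth $k$-form on $\mathbb R^n$, and $X$ is $\alpha$-Hölder for an arbitrary $\alpha>0$. Züst [Züs11] showed that this integral extends continuously from smooth maps when $\alpha>k/(k+1)$, and that this threshold is sharp. Chandra and Singh [CS24] placed his integral in a calculus of distributional forms. These are theories of Young type, and their range of exponents shrinks as $k$ grows.

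For paths, rough path theory removes the threshold. It rests on three facts. Finitely many additional integrals determine all the others continuously [Lyo98]. Every Hölder path can be equipped with such integrals [LV07]. Every algebraically consistent choice of them is a limit of smooth paths [FV06]. We prove the corresponding statements for the integration of forms in every dimension and degree.

### 1.1 Main results

To avoid localising, we take the source to be $\mathbb T^m=(\mathbb R/2\pi\mathbb Z)^m$ and view objects on it as periodic objects on $\mathbb R^m$. Let $\mathcal E$ be the Fréchet space of smooth forms on $\mathbb R^n$. For $\varepsilon\in(0,1)$, let $\Omega_\varepsilon=\bigoplus_k\Omega^k_\varepsilon$ be the Banach space of distributional forms $A$ on $\mathbb T^m$ with $A,\,dA\in C^{\varepsilon-1}$. Such forms can be integrated over every simplex, and $\Omega^k_\varepsilon$ embeds in the space $\Omega^k_{\varepsilon,\varepsilon}$ of [CS24].

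**Theorem 1.1.** *Let $0<\varepsilon<\alpha\le1/2$ and $X\in C^\alpha(\mathbb T^m,\mathbb R^n)$. There are smooth maps $X_j$, converging uniformly to $X$, such that $X_j^*\omega$ converges in $\Omega_\varepsilon$ for every $\omega\in\mathcal E$.*

Thus the limiting Jacobians of every order are essentially as regular as $dX$ itself. The second theorem identifies all possible limits.

**Theorem 1.2.** *Let $\varepsilon,\alpha,X$ be as above, and let $T:\mathcal E\to\Omega_\alpha$ be linear, continuous and degree preserving. There are smooth maps $X_j$, converging uniformly to $X$, with $X_j^*\omega\to T\omega$ in $\Omega_\varepsilon$ for every $\omega\in\mathcal E$ if and only if*

- (a) $Tf=f\circ X$ *for all smooth functions $f$,*
- (b) $Td=dT$,
- (c) $\operatorname{supp}T\omega\subset X^{-1}(\operatorname{supp}\omega)$ *for all $\omega\in\mathcal E$.*

In particular, the identity $X^*(\omega\wedge\omega')=X^*\omega\wedge X^*\omega'$ imposes no further constraint on the limit. The exponent $1/2$ is sharp. For $\varepsilon>1/2$ the limit is determined by $X$, and both theorems fail in general (Proposition 5.2).

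Both theorems come from a notion of *rough map*, for which we prove the following.

- A rough map is determined by finitely many distributions. It pulls back all sufficiently smooth forms, continuously and with Stokes' theorem (Proposition 3.2 and Theorem 4.1).
- For all $\alpha\in(0,1)$ outside a discrete set, every $\alpha$-Hölder map lifts to a rough map, and the lifts can be classified (Theorem 4.1).
- For the same $\alpha$, every rough map is a limit of smooth maps with uniformly bounded $\alpha$-Hölder rough norms (Theorem 5.1). This is the central result.
- Any finite family of rough forms has smooth approximations along which all wedge products converge (Corollary 5.4).
- Fractional Gaussian fields of Hurst index $H>m/(2m+2)$ have canonical lifts, for which Theorem 5.1 gives a support theorem (Theorem 6.1). This range contains $H=1/2$ in every dimension.

Non-abelian holonomy is treated only along curves and for $\alpha>1/4$ (Corollary 5.5). We do not treat surface holonomy.

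### 1.2 Relationship to past work

- The works [Züs11, ST21, AST24, CS24, Bou24, Bou25, HMS25, Jaf25] develop the Young regime; see the survey [Bou26]. The products in [CS24, Thm. 4.1] and [Bou24] require two exponents with sum greater than one.
- With two parameters, enhanced objects were introduced in [CG14, Lee24, CDET24]. The last two papers prove extension theorems for the signature of a given rough surface. To our knowledge, the existence of lifts of general Hölder maps which integrate forms over simplices, and the approximation of general lifts by smooth maps, were not known for $m\ge2$.
- Constructing lifts by reconstruction is an idea of Hairer [Hai14, FH20], and parametrisations of lifts appear in [TZ20, BH21]. The new point in Theorem 4.1 is that the lift can be chosen with values in $\Omega_\varepsilon$.
- Smooth *models* are known to be dense in spaces of models, up to a loss of regularity [BH21]. Lemma 7.1 is a statement of this kind. A smooth model need not come from a smooth map, and Lemma 7.2 closes this gap. Its base case is the classical oscillating example for Jacobians, cf. [Züs11, BN11]. Its iteration is inspired by the generation of Lie brackets through oscillating controls [Liu97] and by Nash's corrugations. See [Sch26] for corrugations of Hölder maps under Pfaffian constraints.

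### 1.3 Outline of the article

Section 2 collects analytic and algebraic preliminaries. Section 3 defines rough maps and their pullbacks, and Section 4 constructs lifts. Section 5 states the approximation theorem and deduces the main results. Section 6 treats Gaussian fields. The approximation theorem is proved in Section 7, which uses only Sections 2 and 3.

**Notation.** We write $\lesssim$ for inequality up to a constant. Let $\mathcal B_r$ be the set of smooth functions supported in the unit ball with $C^r$-norm at most one, and put $\phi^\lambda_x=\lambda^{-m}\phi((\cdot-x)/\lambda)$. For $\gamma<0$, the space $C^\gamma$ is defined by $|A(\phi_x^\lambda)|\lesssim\lambda^\gamma$, uniformly over $x$, $\lambda\in(0,1]$ and $\phi\in\mathcal B_r$. All integers $r>-\gamma$ give equivalent norms. Forms are tested coefficient by coefficient. We freely use that $C^\gamma$ embeds compactly in $C^{\gamma'}$ for $\gamma'<\gamma$.

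## 2 Preliminary notions

### 2.1 Distributional forms

Fix a smooth function $\rho$ of integral one supported in the unit ball, and put $\rho_i(x)=x_i\rho(x)$. Set
$$P_\lambda A=A*\rho_0^\lambda,\qquad K_\lambda A=\sum_{i=1}^m\int_0^\lambda(\iota_{e_i}A)*(\rho_i)_0^\mu\,d\mu .$$
Since $\partial_\mu\rho_0^\mu=-\sum_i\partial_i(\rho_i)_0^\mu$, Cartan's formula gives
$$A=P_\lambda A+K_\lambda dA+dK_\lambda A.\tag{2.1}$$

Let $A\in C^\gamma$ with $\gamma<0$. The integrand defining $K_1A$ is $O(\mu^\gamma)$, its gradient is $O(\mu^{\gamma-1})$, and its value on $\phi_x^\lambda$ is $O((\mu\vee\lambda)^\gamma)$. Hence $K_1:C^\gamma\to C^{\gamma+1}$ is bounded for $\gamma\ne-1$. In particular, every element of $\Omega_\varepsilon$ is of the form $A'+dA''$ with $A',A''\in C^\varepsilon$.

For $A\in\Omega_\varepsilon^k$ and a $k$-simplex or Lipschitz $k$-chain $\sigma$, we can therefore define
$$\int_\sigma A:=\lim_{\delta\to0}\int_\sigma P_\delta A=\int_\sigma(P_\lambda A+K_\lambda dA)+\int_{\partial\sigma}K_\lambda A,\tag{2.2}$$
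where $\lambda\in(0,1]$ is arbitrary. This integral is additive, is continuous in $A$, and satisfies Stokes' theorem. For a simplex with $k\ge1$, the choice $\lambda=\operatorname{diam}\sigma\le1$ bounds it by a multiple of $\|A\|_{\Omega_\varepsilon}(\operatorname{diam}\sigma)^{k-1+\varepsilon}$. By the equivalence of norms in [CS24, Sec. 2.3], this gives $\Omega_\varepsilon^k\hookrightarrow\Omega^k_{\varepsilon,\varepsilon}$.

### 2.2 Reconstruction

We use the reconstruction theorem [Hai14] in the form of [CZ20, Thm. 5.1], transferred to the torus by a partition of unity.

**Proposition 2.1.** *Let $\gamma\neq0$, $\kappa\le0$, $\kappa<\gamma$, and let $r>-\kappa$ be an integer. Let $F_x$ be distributions depending continuously on $x\in\mathbb T^m$ such that, for $\phi\in\mathcal B_r$ and $\lambda\in(0,1]$,*
$$|F_x(\phi_x^\lambda)|\le C\lambda^\kappa,\qquad |(F_x-F_{x'})(\phi_{x'}^\lambda)|\le C\lambda^\kappa(|x-x'|+\lambda)^{\gamma-\kappa}.$$
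*Then there is a distribution $F$ with $|(F-F_x)(\phi_x^\lambda)|\lesssim C\lambda^\gamma$ for the same $\phi$ and $\lambda$. It is unique if $\gamma>0$.*

### 2.3 Polynomial forms

Let $\mathcal P=\bigoplus\mathcal P_w^k$ be the space of polynomial forms on $\mathbb R^n$. Here $\mathcal P_w^k$ is spanned by the monomials $y^\nu dy^J$ of *degree* $k=|J|$ and *weight* $w=|\nu|+|J|$. Write $\omega_z=\omega(\cdot-z)$. For $\omega\in\mathcal P^k_w$, the binomial formula gives
$$\omega_z=\omega_{z'}+\sum_{\omega'}c_{\omega'}\,\omega'_{z'},\qquad|c_{\omega'}|\lesssim|z-z'|^{w-w'},\tag{2.3}$$
where $\omega'$ runs over the monomials of degree $k$ and weight $w'<w$.

Let $\iota$ be contraction with the vector field $\sum_iy^i\partial_i$, and put $\mathcal Q_w^k=\iota\mathcal P_w^{k+1}$. We have $\iota^2=0$, and $d\iota+\iota d=w$ in weight $w$. For $w\ge1$ it follows that
$$\mathcal P_w^k=\mathcal Q_w^k\oplus d\mathcal Q_w^{k-1},\qquad d\text{ is injective on }\mathcal Q_w^k.\tag{2.4}$$
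The space $\mathcal Q_w^k$ is non-zero exactly when $k<n\wedge w$.

### 2.4 Generating series

Introduce central variables $\xi_1,\dots,\xi_n$, and variables $\vartheta_1,\dots,\vartheta_n$ which anticommute with each other and with the $dx^i$. A *term* is an expression $f\,dx^I\xi^\nu\vartheta^J$ whose coefficient $f$ is a distribution on $\mathbb T^m$. It has degree $|I|$, weight $|\nu|+|J|$ and *charge* $|I|-|J|$. A *series* is a formal sum of terms.

Let $D$ and $h$ be the odd derivations determined by
$$D=d\text{ on forms},\quad D\vartheta_i=\xi_i,\quad D\xi_i=0;\qquad h=0\text{ on forms},\quad h\xi_i=\vartheta_i,\quad h\vartheta_i=0.$$
Then $D^2=0$, and $Dh+hD=w$ in weight $w$.

We identify a degree preserving linear map $T$ from $\mathcal P$ to distributional forms with the series $T(e^{y\cdot\xi+dy\cdot\vartheta})$ of charge zero. Up to non-zero constants, this series lists the values of $T$ on monomials. Since $y\cdot\xi+dy\cdot\vartheta=D(y\cdot\vartheta)$, we have the following dictionary.

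- $T$ commutes with $d$ if and only if $DT=0$.
- The map $\omega\mapsto T\omega_z$ is the series $e^{-z\cdot\xi}\,T$.
- Pullback by a smooth map $Y$ is the series $Y^*=e^{Y\cdot\xi+dY\cdot\vartheta}$. In particular $(Y+Z)^*=Y^*Z^*$, the product being that of series.

## 3 Rough maps

Fix $\alpha\in(0,1)$, $s\ge1$ and an integer $r>(s+1)m+1$. A monomial or term of weight $w$ and degree $k$ is given the *order*
$$\gamma_{w,k}=w\alpha-sk.$$
The natural scaling is $s=1$. Larger values of $s$ weaken the bounds below, and will be used for Theorems 1.1 and 1.2.

**Definition 3.1.** A *rough map* over $X\in C^\alpha(\mathbb T^m,\mathbb R^n)$, or a *lift* of $X$, is a degree preserving linear map $\mathbf X$ from $\mathcal P$ to distributional forms such that $\mathbf Xf=f\circ X$ for polynomials $f$, $\mathbf Xd=d\mathbf X$, and
$$[\mathbf X]_\omega:=\sup_{x}\sup_{\lambda\le1}\sup_{\phi\in\mathcal B_{r+k}}\lambda^{-\gamma_{w,k}}\big|(\mathbf X\omega_{X(x)})(\phi_x^\lambda)\big|<\infty\qquad\text{for all }\omega\in\mathcal P_w^k.\tag{3.1}$$
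It is *$\varepsilon$-tame* if it takes values in $C^{\varepsilon-1}$, and hence in $\Omega_\varepsilon$.

By (2.3) and a partition of unity, the range $\lambda\le1$ may be replaced by any other range $\lambda\le\lambda_0$.

Define $[\mathbf X;\mathbf Y]_\omega$ by inserting $\mathbf X\omega_{X(x)}-\mathbf Y\omega_{Y(x)}$ in (3.1). These pseudometrics, for monomials $\omega$, together with $\|X-Y\|_{C^\alpha}$, make the set $\mathcal R=\mathcal R^{\alpha,s}$ of rough maps a complete metrisable space. On the set $\mathcal R_\varepsilon$ of $\varepsilon$-tame rough maps we add the pseudometrics $\|\mathbf X\omega-\mathbf Y\omega\|_{C^{\varepsilon-1}}$. A sequence converges *weakly* in either space if it is bounded in each pseudometric and $\mathbf X_j\omega\to\mathbf X\omega$ as distributions for every $\omega\in\mathcal P$.

We call $(\alpha,s)$ *non-resonant* if $\gamma_{w,k}\ne0$ for all $w\ge1$ and $k\le m$. We set
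$$\varepsilon_*=\min\{\gamma_{w,k}:\ w\ge1,\ 0\le k<m,\ \gamma_{w,k}>0\}\in(0,\alpha].\tag{3.2}$$

### 3.1 Pullback and Stokes' theorem

Let $\mathrm T_z^l\omega$ be the Taylor polynomial of the coefficients of $\omega$ at $z$, up to and excluding order $l$.

**Proposition 3.2.** *Let $\mathbf X\in\mathcal R$, let $B$ be a closed ball containing the range of $X$, and let $l\geq1$ satisfy $\gamma_{k+l,k}>0$. Then $\mathbf X$ has a unique continuous extension to $k$-forms of class $C^l(B)$, and*
$$\big|\mathbf X(\omega-\mathrm T^l_{X(x)}\omega)(\phi_x^\lambda)\big|\lesssim\|\omega\|_{C^l(B)}\,\lambda^{\gamma_{k+l,k}}.\tag{3.3}$$
*On $\mathcal E$ the extension satisfies (a)–(c) of Theorem 1.2. If $\mathbf X$ is $\varepsilon$-tame, it maps $\mathcal E$ continuously to $\Omega_\varepsilon$.*

*If $\mathbf X_j\to\mathbf X$ weakly in $\mathcal R$, then $\mathbf X_j\omega\to\mathbf X\omega$ as distributions for every $\omega\in\mathcal E$. If $\mathbf X_j\to\mathbf X$ weakly in $\mathcal R_\varepsilon$, this convergence holds in $\Omega_{\varepsilon'}$ for every $\varepsilon'<\varepsilon$.*

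*Proof.* Put $F_x=\mathbf X\mathrm T^l_{X(x)}\omega$, and expand $\mathrm T^l_{X(x)}\omega-\mathrm T^l_{X(x')}\omega$ in monomials centred at $X(x')$. By Taylor's theorem, the coefficients in weight $w$ are $O(\|\omega\|_{C^l}|x-x'|^{\alpha(k+l-w)})$. So Proposition 2.1 applies with $\kappa=\gamma_{k,k}$ and $\gamma=\gamma_{k+l,k}$. We define $\mathbf X\omega$ to be the reconstruction, which gives (3.3).

For polynomial $\omega$, the original $\mathbf X\omega$ satisfies a bound of the same order by (3.1), so the two definitions agree. The extension is continuous by (3.3). Its uniqueness, its independence of $l$, and properties (a) and (b) follow from the density of polynomials. If $\omega$ vanishes near $X(x_0)$, then (3.3) shows that $P_\lambda\mathbf X\omega\to0$ uniformly near $x_0$. This is (c).

In the tame case the $F_x$ are bounded in $C^{\varepsilon-1}$, so (3.3) gives $\|\mathbf X\omega\|_{C^{\varepsilon-1}}\lesssim\|\omega\|_{C^l}$. All these estimates are uniform on bounded sets of rough maps. The convergence statements therefore follow from the density of polynomials and compact embedding. ∎

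In the natural scaling, the integrals are limits of compensated Riemann sums.

**Lemma 3.3.** *Let $s=1$ and $\mathbf X\in\mathcal R_\varepsilon$. Let $\sigma$ be a $k$-simplex of diameter $\lambda\le1$, let $x\in\sigma$, and let $\omega$ be a smooth $k$-form with $\mathrm T_{X(x)}^l\omega=0$, where $l\ge0$. Then*
$$\Big|\int_\sigma\mathbf X\omega\Big|\lesssim\lambda^{(k+l)\alpha},$$
*uniformly over bounded sets of $\mathbf X$ and of $\omega$.*

*Proof.* Take $x'\in\sigma$ and $\mu\le\lambda$, and expand $\omega$ at $X(x')$ to high order. A monomial of weight $w$ has coefficient $O(\lambda^{\alpha(k+l-w)})$. Its image under $\mathbf X$, tested against $\phi_{x'}^\mu$, is at most a multiple of
$$\mu^{\gamma_{w,k}}\wedge\mu^{\varepsilon-1}\le(\mu/\lambda)^{\varepsilon-1}\lambda^{\gamma_{w,k}}.$$
Estimating the remainder by (3.3), we get
$$|\mathbf X\omega(\phi_{x'}^\mu)|\lesssim(\mu/\lambda)^{\varepsilon-1}\lambda^{(k+l)\alpha-k}.$$
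The same argument bounds $\mathbf Xd\omega$, with an additional factor $\lambda^{-1}$. Now insert both bounds in (2.2). ∎

Consequently, if $(k+l)\alpha>k$, then for any smooth $k$-form $\omega$ and any points $x_\tau\in\tau$,
$$\int_\sigma\mathbf X\omega=\lim_{j\to\infty}\sum_{\tau\in\mathcal K_j}\int_\tau\mathbf X\mathrm T^l_{X(x_\tau)}\omega$$
along every sequence of subdivisions $\mathcal K_j$ which is regular in the sense of [CS24]. For $l=1$, this formula and Stokes' theorem give Züst's recursive construction.

### 3.2 Translations and defects

We say that a series is $O(C)$ *at* $(x,\lambda)$ if each of its coefficients of order $\gamma$ and degree $k$, tested against $\phi_x^\lambda$ with $\phi\in\mathcal B_{r+k}$, is $O(C\lambda^\gamma)$. All estimates on series are meant coefficient by coefficient. Thus (3.1) says that $e^{-X(x)\cdot\xi}\mathbf X$ is $O(1)$ at every $(x,\lambda)$. Two operations preserve such a bound.

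- **(R1)** Applying $D$. This follows by integrating by parts, since $s\ge1$.
- **(R2)** Multiplying by a smooth series whose coefficients of order $\gamma$ have $l$-th derivatives $O(\lambda^{\gamma-l})$ on $B(x,\lambda)$, for every $l\geq0$. Such coefficients can be absorbed into the test function.

**Definition 3.4.** A *defect* is a series $W=1+Da$, where $a$ is smooth, has charge $-1$, and has only terms of negative order. It is *elementary* if $a$ is a single term.

Defects generalise pure area rough paths; compare [BFPP22] and the "pure level-3" surface of [CDET24].

**Lemma 3.5.** *Let $Y$ be a smooth map and $W$ a defect. Multiplication by $Y^*W$ maps each of $\mathcal R$ and $\mathcal R_\varepsilon$ continuously into itself, and sends lifts of $X$ to lifts of $X+Y$. Every defect is a finite product of elementary defects.*

*Proof.* Terms of negative order have positive degree. So $Y^*W\mathbf X$ has degree zero part $e^{(X+Y)\cdot\xi}$, and it is $D$-closed. Moreover,
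$$e^{-(X+Y)(x)\cdot\xi}\,Y^*W\mathbf X=\big(e^{(Y-Y(x))\cdot\xi}e^{dY\cdot\vartheta}W\big)\,e^{-X(x)\cdot\xi}\mathbf X.$$
The bracket satisfies the hypothesis of (R2) and does not depend on $\mathbf X$. Multiplication by smooth functions is also continuous on $C^{\varepsilon-1}$. This proves the first claim.

For the second, note that
$$(1+Da)(1+Da')=1+D(a+a'+a\,Da').$$
If $a'$ is a single term of positive degree, then $(Da')^2=0$, so $1+Da'$ has inverse $1-Da'$. Multiplying $1+Da$ by $1-Da'$, for each term $a'$ of minimal weight in $a$, raises the minimal weight. This process stops, because terms of negative order have weight less than $sm/\alpha$. ∎

Since $1=0^*$ is a tame rough map, so is every $Y^*W$.

## 4 Existence of lifts

**Theorem 4.1.** *Let $(\alpha,s)$ be non-resonant and $0<\varepsilon\le\varepsilon_*$. Every $X\in C^\alpha$ has an $\varepsilon$-tame lift.*

*More precisely, any lift defined on the weights less than $w$ extends to weight $w$, and it has an $\varepsilon$-tame extension if it is $\varepsilon$-tame. Its extensions form an affine space modelled on*
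$$\bigoplus_{k:\ \gamma_{w,k}<0}\operatorname{Hom}\big(\mathcal Q_w^k,\ C^{\gamma_{w,k}}(\mathbb T^m,\Lambda^k)\big).$$

*Proof.* We start from $\mathbf X1=1$ and argue by induction on $w$. By (2.4), it suffices to define $\mathbf X$ on a basis of each $\mathcal Q_w^k$ and to set $\mathbf Xd\omega=d\mathbf X\omega$. The bound (3.1) for $d\omega$ then follows from that for $\omega$ by integrating by parts. For $k=0$ we take $\mathbf X\omega=\omega\circ X\in C^\alpha\subset\Omega_\varepsilon^0$.

Let $1\le k\le m$, $\omega\in\mathcal Q_w^k$ and $\gamma=\gamma_{w,k}$. The form $\omega-\omega_{X(x)}$ involves only lower weights, so
$$F_x=\mathbf X(\omega-\omega_{X(x)})$$
is already defined. A distributional form $A$ is an admissible value of $\mathbf X\omega$ exactly when
$$|(A-F_x)(\phi_x^\lambda)|\lesssim\lambda^\gamma.\tag{4.1}$$
By (2.3) and the induction hypothesis,
$$|(F_x-F_{x'})(\phi_{x'}^\lambda)|\lesssim\sum_{k\le w'<w}|x-x'|^{\alpha(w-w')}\lambda^{\gamma_{w',k}},\qquad|F_x(\phi_x^\lambda)|\lesssim\lambda^{\gamma_{k,k}}.$$
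Proposition 2.1 therefore gives a solution $A$ of (4.1). It is unique if $\gamma>0$. If $\gamma<0$, it is unique up to adding an arbitrary element of $C^\gamma$. This proves existence and the classification.

Suppose now that the lower weights are $\varepsilon$-tame. Then $F_x$ and $dF_x$ are bounded in $C^{\varepsilon-1}$, and (4.1) gives
$$|A(\phi_x^\lambda)|\lesssim\lambda^{\varepsilon-1}+\lambda^\gamma,\qquad|dA(\phi_x^\lambda)|\lesssim\lambda^{\varepsilon-1}+\lambda^{\gamma-1}.$$
We find a solution of (4.1) in $\Omega_\varepsilon$ by distinguishing three cases.

- If $\gamma>0$, then either $k=m$ and $dA=0$, or $\gamma\ge\varepsilon$ by (3.2). Either way $A\in\Omega_\varepsilon$.
- If $\varepsilon-1\le\gamma<0$, then $A\in C^{\varepsilon-1}$ and $dA\in C^{\gamma-1}$. Hence $K_1dA\in C^\gamma$, and $A-K_1dA\in C^{\varepsilon-1}$ also solves (4.1). By (2.1), its exterior derivative is the smooth form $dP_1A$.
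- If $\gamma<\varepsilon-1$, then the zero form solves (4.1). ∎

A lift is thus determined by $X$ and its values on weights less than $sm/\alpha$. For $s=1$, free parameters occur in a degree $k\le m\wedge(n-1)$ exactly when $\alpha<k/(k+1)$, that is, below Züst's threshold. The construction involves choices, as it must already for paths [CF26].

## 5 Limits of smooth maps

We now state the approximation theorem, whose proof is deferred to Section 7.

**Theorem 5.1.** *Let $(\alpha,s)$ be non-resonant, and assume that $s=1$ or $\alpha<1/2$. For every $\mathbf X\in\mathcal R$ there are smooth maps $X_j$ with $X_j^*\to\mathbf X$ weakly in $\mathcal R$. If $\mathbf X\in\mathcal R_\varepsilon$ with $\varepsilon\le\varepsilon_*$, they can be chosen so that $X_j^*\to\mathbf X$ weakly in $\mathcal R_\varepsilon$.*

Conversely, the conditions of Definition 3.1 pass to distributional limits of bounded sequences. So rough maps are exactly the limits of bounded sequences of smooth maps.

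*Proof of Theorem 1.1.* After decreasing $\alpha$, we may assume $\varepsilon<\alpha<1/2$. Take an integer $L\ge1/\alpha$ and $0<\eta<(\alpha-\varepsilon)/m$, and put $s=L\alpha+\eta$. Then
$$\gamma_{w,k}=(w-Lk)\alpha-k\eta.$$
So $(\alpha,s)$ is non-resonant, and $\varepsilon_*=\alpha-(m-1)\eta>\varepsilon$. Theorem 4.1 gives an $\varepsilon_*$-tame lift of $X$. Theorem 5.1 and Proposition 3.2 give the required sequence. ∎

*Proof of Theorem 1.2.* Conditions (a) and (b) clearly pass to the limit. So does (c): if $X(x_0)\notin\operatorname{supp}\omega$, then $X_j^*\omega$ vanishes on a fixed neighbourhood of $x_0$ for all large $j$.

Conversely, assume (a)–(c), and choose $\alpha$ and $s$ as in the previous proof. By continuity, $\|T\omega\|_{\Omega_\alpha}\lesssim\|\omega\|_{C^l(B)}$ for some $l$ and some ball $B$. We take $L$ so large that $s\ge1+l\alpha$.

Let $\omega\in\mathcal P_w^k$ with $k\ge1$. Choose a cutoff $\chi$ at scale comparable to $\lambda^\alpha$ about $X(x)$, equal to one near $X(\overline{B(x,\lambda)})$. By (c),
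$$|(T\omega_{X(x)})(\phi_x^\lambda)|=|T(\chi\omega_{X(x)})(\phi_x^\lambda)|\lesssim\lambda^{\alpha-1}\lambda^{\alpha(w-k-l)}\le\lambda^{\gamma_{w,k}}.$$
For $k=0$, the bound (3.1) follows from (a). Hence $T|_{\mathcal P}$ is an $\varepsilon_*$-tame rough map. Its extension to $\mathcal E$ is $T$, by the density of polynomials. Theorem 5.1 and Proposition 3.2 complete the proof. ∎

**Proposition 5.2.** *Let $1/2<\varepsilon<\alpha<1$. Suppose that smooth maps $X_j\to X$ satisfy $X_j^*\omega\to T\omega$ in $\Omega_\varepsilon$ for all $\omega\in\mathcal E$. Then $T$ is determined by $X$. For these exponents, Theorem 1.2 fails whenever $n\ge2$, and Theorem 1.1 fails whenever $(m\wedge n)(1-\alpha)>1-\varepsilon$.*

*Proof.* Young's product $C^\varepsilon\times C^{\varepsilon-1}\to C^{\varepsilon-1}$ is continuous. Hence
$$T(f\,dy^J)=(f\circ X)\,Tdy^J,\qquad T(dy^i\wedge dy^J)=d(X^i\,Tdy^J).$$
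By induction on the degree, $T$ is determined by $X$, and it is the classical pullback on any open set where $X$ is smooth.

Now define $Tf=f(0)$ on functions, $T\omega=d\omega|_0(e_1,e_2)\,dx^1$ on $1$-forms, and $T=0$ in higher degrees. This operator satisfies (a)–(c) with $X=0$. It differs from $0^*$, so it is not a limit.

Finally, let $k=m\wedge n$ and $\bar x=(x_1,\dots,x_k)$. Take $X\in C^\alpha$ equal to $(|\bar x|^{\alpha-1}\bar x,0)$ near the origin. Where $\bar x\ne0$, its Jacobian in these variables is $\alpha|\bar x|^{-k(1-\alpha)}$. Testing at scale $\lambda$ at a point with $|\bar x|=2\lambda$ shows that this is not the restriction of an element of $C^{\varepsilon-1}$ when $k(1-\alpha)>1-\varepsilon$. ∎

We record three consequences.

**Corollary 5.3.** *Let $X:M\to M'$ be a Hölder map between closed smooth manifolds. There are smooth maps $X_j:M\to M'$, converging uniformly to $X$, such that $\int_\Sigma X_j^*\omega$ converges for every smooth form $\omega$ on $M'$ and every Lipschitz chain $\Sigma$ in $M$.*

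*Proof.* Embed $M$ in a torus and $M'$ in $\mathbb R^n$, and extend $X$ to a Hölder map on the torus. Apply Theorem 1.1, restrict to $M$, and compose with a tubular retraction $\pi$ onto $M'$. The integrals converge by (2.2), applied to the pullbacks of a cutoff of $\pi^*\omega$. ∎

**Corollary 5.4.** *Let $0<\varepsilon<\alpha\le1/2$ and $A_1,\dots,A_p\in\Omega_\alpha$. There are smooth forms $A_{i,j}$ such that, as $j\to\infty$, $A_{i,j}\to A_i$ in $\Omega_\varepsilon$ and every wedge product of the $A_{i,j}$ and $dA_{i,j}$ converges in $\Omega_\varepsilon$.*

*Proof.* Write $A_i=A_i'+dA_i''$ with $A_i',A_i''\in C^\alpha$. Apply Theorem 1.1 to the map $X$ listing all their coefficients, and define $A_{i,j}$ by replacing $X$ with $X_j$. Each wedge product equals $\sum_IX_j^*\omega_I\wedge dx^I$ for fixed polynomial forms $\omega_I$. ∎

**Corollary 5.5.** *Let $s=1$ and $\alpha>1/4$. Suppose that $X_j$ are smooth and $X_j^*\to\mathbf X$ weakly in $\mathcal R_\varepsilon$. For every smooth connection on $\mathbb R^n$ with compact structure group, the holonomy of its pullback by $X_j$ along any polygonal path converges. The limit does not depend on the approximating sequence.*

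*Proof.* Let $S$ be the signature of $X_j$ along a segment $[x,x']$, and put $z=X_j(x)$. The shuffle relation gives
$$S^{ab}=\int_{[x,x']}X_j^*(y^ady^b)_z,\qquad S^{abc}=S^{ab}S^c-\int_{[x,x']}X_j^*(y^ay^cdy^b)_z .$$
So the first three levels converge, to limits determined by $\mathbf X$. They obey uniform $\alpha$-Hölder rough path bounds by Lemma 3.3. By interpolation, they converge as $\alpha'$-Hölder rough paths for $1/4<\alpha'<\alpha\wedge\frac13$. Solutions of differential equations with smooth coefficients are continuous in this topology [Lyo98, FV10]. ∎

## 6 Application to random fields

In this section $s=1$. Let $\zeta$ be $\mathbb R^n$-valued white noise on $\mathbb T^m$, and let
$$X=(1-\Delta)^{-(m+2H)/4}\zeta,\qquad\frac m{2m+2}<H<1.$$
Fix an even function $\chi\in C_c^\infty(\mathbb R^m)$ equal to one near the origin. Define $X_\delta$ by multiplying the $q$-th Fourier coefficient of $X$ by $\chi(\delta q)$.

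**Theorem 6.1.** *For $\alpha<H$, the pullbacks $X_\delta^*$ converge in probability in $\mathcal R^{\alpha,1}$ to a lift $\mathbf X$ of $X$. The support of the law of $\mathbf X$ is the closure of $\bigcup_{\alpha'>\alpha}\mathcal R^{\alpha',1}$ in $\mathcal R^{\alpha,1}$.*

For $m=1$ the condition on $H$ is that of Coutin and Qian [CQ02]. The translation argument below is the usual one for Gaussian rough paths [FV10]. Theorem 5.1 is what identifies the support.

**Lemma 6.2.** *Let $H$ be as above and $\alpha<H$. Let $G$ be a smooth, centred, stationary, vector valued Gaussian field with $\mathbb E|G(0)|^2\le1$. Suppose that the functions*
$$v^{ab}(x)=\mathbb E[(G^a(x)-G^a(0))G^b(0)]$$
*are even and satisfy $|\nabla^lv^{ab}(x)|\le|x|^{2H-l}$ for $l\le2$ and $0<|x|\le2$. Then each moment of $\|G\|_{C^\alpha}$ and of $[G^*]_\omega$ is bounded uniformly over such $G$.*

*Proof.* Kolmogorov's criterion handles $\|G\|_{C^\alpha}$, and hence degree zero. For a monomial $\omega\in\mathcal P_w^k$ with $1\le k\le m$, we claim that
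$$\mathbb E\big|(G^*\omega_{G(0)})(\phi_0^\lambda)\big|^2\lesssim\lambda^{2(wH-k)},\qquad\phi\in\mathcal B_1.\tag{6.1}$$

The covariance of $G-G(0)$ is $v(x-x')-v(x)-v(x')$. Wick's formula writes the left side of (6.1) as a finite sum of integrals, against $\phi_0^\lambda(x)\phi_0^\lambda(x')$, of wedge products of $w$ covariances. Pairing two differentials at the same point gives zero, because Hessians are symmetric. Since $\nabla v(0)=0$, the other covariances are of three kinds:

- scalars, which are $O(\lambda^{2H})$;
- $1$-forms, which are sums of first derivatives of $v$ at $x$, $x'$ or $x-x'$;
- $2$-forms $d_xd_{x'}v(x-x')$.

If there are $p$ factors of the third kind, there are $2(k-p)$ of the second. The bounds on the factors have total homogeneity $2(wH-k)$. So (6.1) follows by scaling, provided the singular powers of $|x|$, $|x'|$ and $|x-x'|$ have total exponent less than $m$.

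If $H>1/2$, that exponent is $(2-2H)p<m$. If $H\le1/2$ and $p<k$, it is
$$2k-2H(2k-p)\le2k-2H(k+1)<m.$$
If $H\le1/2$ and $p=k$, the product of the $2$-forms is $d_x$-exact, and we integrate by parts once. One $2$-form becomes a $1$-form, and the derivative falls on the test function or on a scalar. The exponent is again at most $2k-2H(k+1)$. This proves (6.1).

Next, expand $\phi\in\mathcal B_r$ in Fourier modes multiplied by a fixed cutoff. The coefficients are $O((1+|q|)^{-r})$, the modes have $C^1$-norm $O(1+|q|)$, and $r>m+1$. By stationarity and the equivalence of moments for Gaussian polynomials, we obtain, for $\lambda\le1/2$ and every $t<\infty$,
$$\Big\|\sup_{\phi\in\mathcal B_r}\big|(G^*\omega_{G(x)})(\phi_x^\lambda)\big|\Big\|_{L^t}\lesssim\lambda^{wH-k}.$$
Divide by $\lambda^{w\alpha-k}$ and sum the $t$-th moments over dyadic $\lambda$ and over $x$ in a grid of mesh $\lambda$. The sum converges once $t(H-\alpha)>m$. Other values of $(x,\lambda)$ are reached by recentring at a nearby grid point, using (2.3) and the bound on $\|G\|_{C^\alpha}$. ∎

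*Proof of Theorem 6.1.* Choose $H'<H$ larger than both $\alpha$ and $m/(2m+2)$. For $\delta'\le\delta\le1$, put
$$\eta=\delta^{H-H'},\qquad G=\big(X_\delta,\ \eta^{-1}(X_{\delta'}-X_\delta)\big).$$
The covariances of $G$ have even Fourier symbols whose $l$-th derivatives are $O((1+|q|)^{-m-2H'-l})$, uniformly in $\delta$ and $\delta'$. Their dyadic blocks at frequency $2^j$ therefore have $l$-th derivatives $O(2^{j(l-2H')}(1+2^j|x|)^{-3})$ for $|x|\le2$, and have vanishing gradient at the origin. Summing over $j$ shows that a fixed multiple of $G$ satisfies the hypotheses of Lemma 6.2 with $H'$ in place of $H$.

The fields $X_\delta$, $X_{\delta'}$ and $X_{\delta'}-X_\delta$ are the images of $G$ under the linear maps sending $(y,y')$ to $y$, $y+\eta y'$ and $\eta y'$. Pulling $\omega$ back by these maps gives
$$\mathbb E\,[X_\delta^*;X_{\delta'}^*]_\omega+\mathbb E\,[(X_{\delta'}-X_\delta)^*;1]_\omega+\mathbb E\|X_{\delta'}-X_\delta\|_{C^\alpha}\lesssim\eta.\tag{6.2}$$
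This proves convergence. It also shows that the support $\Sigma$ lies in the closure of the smooth maps, which is separable.

Let $Y$ be a trigonometric polynomial. By Lemma 3.5, the same limiting procedure assigns to $X+Y$ the lift $Y^*\mathbf X$. The laws of $X+Y$ and $X$ are equivalent by the Cameron–Martin theorem, so $Y^*\Sigma=\Sigma$. Since this holds for every $Y$, we have $(-X_\delta)^*\mathbf X\in\Sigma$ almost surely. By (6.2) and Fatou's lemma, $(-X_\delta)^*\mathbf X\to1$ in probability. Hence $\Sigma$ contains $1$, and therefore every $Y^*$. So $\Sigma$ is the closure of the smooth maps.

It remains to show that this closure contains every $\mathbf Y\in\mathcal R^{\alpha',1}$ with $\alpha'>\alpha$. After decreasing $\alpha'$, we may assume it is irrational. Theorem 5.1 gives smooth $Y_j$ with $Y_j^*\to\mathbf Y$ weakly in $\mathcal R^{\alpha',1}$. In each pseudometric of $\mathcal R^{\alpha,1}$, the scales $\lambda\le\lambda_0$ contribute $O(\lambda_0^{\alpha'-\alpha})$. The contribution of the other scales tends to zero, because $Y_j\to Y$ uniformly and each $Y_j^*\omega$ converges in $C^{-m-1}$ by compact embedding. So $Y_j^*\to\mathbf Y$ in $\mathcal R^{\alpha,1}$. ∎

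## 7 Proof of the approximation theorem

We assume the hypotheses of Theorem 5.1 and fix $0<\varepsilon\le\varepsilon_*$. First we approximate a rough map by smooth maps carrying defects. Then we produce the defects by oscillations.

### 7.1 Mollification

**Lemma 7.1.** *Every $\mathbf X\in\mathcal R$ is a weak limit in $\mathcal R$ of rough maps $Y^*W$, where $Y$ is smooth and $W$ is a defect. The same holds in $\mathcal R_\varepsilon$.*

*Proof.* Put $Y=P_\delta X$ and $U=P_\delta\mathbf X$. Call a smooth series *$\delta$-regular* if its coefficients of order $\gamma$ have $l$-th derivatives $O(\delta^{\gamma-l})$ for every $l\geq0$, uniformly in $\delta$. This property is preserved by products, by $D$ and by $h$.

The series $V=(-Y)^*U$ is $\delta$-regular. To check this at a point $x$, write
$$V=e^{-dY\cdot\vartheta}\;e^{-(Y-X(x))\cdot\xi}\;P_\delta\big(e^{-X(x)\cdot\xi}\mathbf X\big).$$
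The first two factors obey the required bounds at $x$ because $X\in C^\alpha$ and $s\ge1$. The third does so by (3.1).

Now $DV=0$, and the weight zero part of $V$ is $1$. Hence $V=1+Dc$, where $c$ is obtained by applying $w^{-1}h$ to the part of $V$ of each weight $w\ge1$. The series $b=e^{dY\cdot\vartheta}c$ is $\delta$-regular, has charge $-1$, and satisfies
$$U=Y^*+D(e^{Y\cdot\xi}b).$$
By non-resonance, we can split $b=b_++b_-$ into its terms of positive and of negative order. Define
$$\mathbf X_\delta=U-D(e^{Y\cdot\xi}b_+)=Y^*W,\qquad W=1+D(e^{-dY\cdot\vartheta}b_-).$$
Since $dY\cdot\vartheta$ has order $\alpha-s<0$, the series $W$ is a $\delta$-regular defect.

*Convergence.* The coefficients of $e^{Y\cdot\xi}b_+$ tend to zero uniformly. So $\mathbf X_\delta\to\mathbf X$ as distributions.

*Boundedness in $\mathcal R$.* The maps $Y$ are bounded in $C^\alpha$. For $\lambda\le\delta$, write
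$$e^{-Y(x)\cdot\xi}\mathbf X_\delta=e^{(Y-Y(x))\cdot\xi}\,\big(e^{dY\cdot\vartheta}W\big).$$
The bracket has only terms of order $\gamma\le0$, with coefficients $O(\delta^\gamma)$, and $\delta^\gamma\le\lambda^\gamma$. So the product is $O(1)$ at $(x,\lambda)$.

For $\lambda\ge\delta$, write instead
$$e^{-Y(x)\cdot\xi}\mathbf X_\delta=e^{-Y(x)\cdot\xi}U-D\big(e^{(Y-Y(x))\cdot\xi}b_+\big).$$
The first summand is $O(1)$ at $(x,\lambda)$. Indeed, mollification turns $\phi_x^\lambda$ into a test function at scale $2\lambda$, and $|Y(x)-X(x)|\lesssim\lambda^\alpha$. In the second summand, the terms of $b_+$ have order $\gamma>0$, so again $\delta^\gamma\le\lambda^\gamma$. It is therefore $O(1)$ by (R1).

*Boundedness in $\mathcal R_\varepsilon$.* If $\mathbf X$ is $\varepsilon$-tame, the coefficients of $U$ are bounded in $C^{\varepsilon-1}$. By (3.2), the coefficients of $e^{Y\cdot\xi}b_+$ in degrees less than $m$ are $O(\delta^\varepsilon)$, with gradients $O(\delta^{\varepsilon-1})$. They are thus bounded in $C^\varepsilon$. The terms of degree $m$ are bounded and are annihilated by $d$. So the coefficients of $D(e^{Y\cdot\xi}b_+)$ are bounded in $C^{\varepsilon-1}$. ∎

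### 7.2 Oscillation

Let $\mathcal S$ be the closure of $\{Y^*:Y\text{ smooth}\}$ in the metric topology of $\mathcal R_\varepsilon$. By Lemma 3.5, $Y^*\mathcal S\subset\mathcal S$ for every smooth $Y$.

**Lemma 7.2.** *Every elementary defect belongs to $\mathcal S$.*

*Proof.* Let $W=1+Da$, where
$$a=f\,dx^I\xi^\nu\vartheta^J,\qquad|I|=k,\quad|J|=k+1,\quad w=|\nu|+k+1,\quad\gamma_{w,k}<0.$$
The numbers $\gamma_{j+1,j}$ decrease with $j$. Let $k_0$ be the first index at which they are negative, so that $1\le k_0\le k\le m$. We claim that
$$\alpha<\frac{k_0}{k_0+1}<1-\varepsilon.\tag{7.1}$$
If $\alpha<1/2$, then $k_0=1$, and (7.1) follows from $\varepsilon\le\alpha$. If $s=1$, the first inequality holds by the choice of $k_0$. Minimality and non-resonance give $\gamma_{k_0,k_0-1}>0$, so
$$\varepsilon\le k_0\alpha-k_0+1<\frac1{k_0+1}.$$

We argue by induction on $w$, and construct $U_N\in\mathcal S$ converging to $W$ as the integer $N$ tends to infinity.

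*Step 1: construction.* In each of three cases we choose $\beta\in(\alpha,1-\varepsilon)$, a set $I'\subset I$, target indices $\ell_i$ for $i\in I'$, and a series $b$ depending on $N$. We then put
$$u_i=N^{-\beta}\sin(Nx_i),\qquad Z=\sum_{i\in I'}u_ie_{\ell_i},\qquad U_N=Z^*(1+Db).$$
Note that
$$Z^*=\prod_{i\in I'}e^{u_i\xi_{\ell_i}}(1+du_i\,\vartheta_{\ell_i}).\tag{7.2}$$
Signs $\pm$ below are chosen to make the stated identities hold.

*Case 1: $\nu=0$ and $k=k_0$.* Take $\beta=k/(k+1)$ and $I'=I$, and enumerate $J$ as $\{\ell_i:i\in I\}\cup\{\ell\}$. Put
$$g=\pm2^kN^{-\beta}f\prod_{i\in I}\cos(Nx_i),\qquad b=\sum_{t\ge1}\frac{g^t}{t!}\,\xi_\ell^{t-1}\vartheta_\ell .$$
Then $1+Db=(ge_\ell)^*$, so $U_N=(Z+ge_\ell)^*\in\mathcal S$. Since $k(1-\beta)=\beta$, the series $Z^*b$ contains the product
$$\Big(\prod_{i\in I}du_i\,\vartheta_{\ell_i}\Big)g\,\vartheta_\ell=\prod_{i\in I}(1+\cos2Nx_i)\;a.$$

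*Case 2: $\nu=0$ and $k>k_0$.* Take any $\beta\in(\alpha,1-\varepsilon)$, $I'=\{i\}\subset I$ and $\ell_i\in J$. Put
$$b=\pm2N^{\beta-1}\cos(Nx_i)\,f\,dx^{I\setminus\{i\}}\vartheta^{J\setminus\{\ell_i\}}.$$
Then $Z^*b$ contains $du_i\,\vartheta_{\ell_i}b=(1+\cos2Nx_i)\,a$.

*Case 3: $\nu\ne0$.* Take $\beta\in(\alpha,1-\varepsilon)$ with $\beta-\alpha+\gamma_{w,k}<0$. Take $I'=\{i\}\subset I$ and $\ell_i$ with $\nu_{\ell_i}\ge1$. Put
$$b=2N^\beta\sin(Nx_i)\,f\,dx^I\xi^{\nu-e_{\ell_i}}\vartheta^J.$$
Then $Z^*b=e^{u_i\xi_{\ell_i}}b$ contains $u_i\xi_{\ell_i}b=(1-\cos2Nx_i)\,a$.

In Cases 2 and 3, $b$ has weight $w-1$ and negative order. So $1+Db\in\mathcal S$ for each fixed $N$ by the induction hypothesis, and hence $U_N\in\mathcal S$. In all three cases, $U_N$ lifts a map $Z_N$ with
$$\|Z_N\|_{L^\infty}\lesssim N^{-\beta},\qquad\|Z_N\|_{C^\alpha}\lesssim N^{\alpha-\beta}.\tag{7.3}$$

*Step 2: the errors.* We have
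$$U_N-W=(Z^*-1)+D(Z^*b-a).$$
In each weight, all series involved are finite sums of *waves* $N^pe^{\mathrm iNq\cdot x}\tau$. Here $q\in\mathbb Z^{I'}$, and $\tau$ is a smooth complex term independent of $N$. If $\tau$ has order $\gamma$, we call $p+\gamma$ the *excess* of the wave.

Excess is additive under products, and $D$ does not increase it because $s\geq1$. The waves of $Z_N\cdot\vartheta$, $Z_N\cdot\xi$, $b$ and $a$ have negative excess. This gives:

**(i)** All waves of $U_N-W$, $W-1$ and $e^{-Z_N\cdot\xi}U_N-1$ have negative excess.

We also claim:

**(ii)** Each wave of $U_N-W$ either has $p<0$, or has $q\ne0$ and $p<1-\varepsilon$.

First expand $Z^*-1$ using (7.2). A product containing no $du_i$ has $p<0$. A product containing some $du_i$ has mean zero in $x_i$, so its waves have $q\ne0$. They also have $p\le|I'|(1-\beta)$. This bound equals $\beta$ in Case 1, and equals $1-\beta<1-\alpha$ in the other cases. Either way it is less than $1-\varepsilon$.

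Next consider $Z^*b-a$. The term $a$ cancels the non-oscillating part of the product singled out in Step 1. Every remaining wave is of one of two types.

- It has $p\le\beta-1$. These waves come from the products in Cases 1 and 2 which omit some $du_i$. Applying $D$ raises $p$ by at most one, and only when $q\neq0$.
- It contains $dx^i$ for every $i\in I'$, has $p\le\beta$, and has $q\ne0$ unless $p<0$. Applying $D$ changes neither $p$ nor $q$, since $d(e^{\mathrm iNq\cdot x})\wedge dx^{I'}=0$.

As $\beta<1-\varepsilon$, this proves (ii).

*Step 3: convergence.* A wave tested against $\phi_x^\lambda$ is $O(N^p)$. If $q\ne0$, integration by parts improves this to
$$O\big(N^p(1+N\lambda)^{-r}\big).\tag{7.4}$$
Such a wave has $C^{\varepsilon-1}$-norm $O(N^{p-1+\varepsilon})$. By (ii), every coefficient of $U_N-W$ therefore tends to zero in $C^{\varepsilon-1}$. In view of (7.3), it remains to show that $e^{-Z_N(x)\cdot\xi}U_N-W$ is $o(1)$ at $(x,\lambda)$, uniformly in $x$ and $\lambda$.

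Suppose that $\lambda\ge1/N$, and consider a wave of $U_N-W$ of order $\gamma$. If $q\ne0$, then (7.4) is $O(N^{p+\gamma}\lambda^\gamma)$, because $\gamma\geq-sm>-r$. If $q=0$, we use $N^p\le(N^p\vee N^{p+\gamma})\lambda^\gamma$. By (i) and (ii), $U_N-W$ is thus $o(1)$ at $(x,\lambda)$. Now write
$$e^{-Z_N(x)\cdot\xi}U_N-W=e^{-Z_N(x)\cdot\xi}(U_N-W)+\big(e^{-Z_N(x)\cdot\xi}-1\big)W.$$
Since $|Z_N(x)|\lesssim N^{\alpha-\beta}\lambda^\alpha$, both summands are $o(1)$.

Suppose that $\lambda\le1/N$. The series $e^{-Z_N\cdot\xi}U_N$ is the product of $e^{dZ_N\cdot\vartheta}$ with a defect. So $e^{-Z_N\cdot\xi}U_N-1$, like $W-1$, has only terms of order $\gamma<0$. For these, $N^p\le N^{p+\gamma}\lambda^\gamma$. By (i), the coefficients of both series are pointwise $o(\lambda^\gamma)$. Finally,
$$e^{-Z_N(x)\cdot\xi}U_N=e^{(Z_N-Z_N(x))\cdot\xi}\;e^{-Z_N\cdot\xi}U_N,$$
and $|Z_N-Z_N(x)|=o(\lambda^\alpha)$ on $B(x,\lambda)$ by (7.3). Hence $e^{-Z_N(x)\cdot\xi}U_N-1$ and $W-1$ are both $o(1)$ at $(x,\lambda)$.

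We conclude that $U_N\to W$ in $\mathcal R_\varepsilon$. ∎

### 7.3 Proof of Theorem 5.1

Let $W$ be an elementary defect. By Lemma 7.2, $WY^*=Y^*W\in\mathcal S$ for every smooth $Y$. Multiplication by $W$ is continuous, so $W\mathcal S\subset\mathcal S$. By the factorisation in Lemma 3.5, $\mathcal S$ therefore contains $Y^*W$ for every smooth $Y$ and every defect $W$.

Given $\mathbf X$, let $\mathbf X_{1/j}\in\mathcal S$ be the approximations of Lemma 7.1. Choose smooth $X_j$ such that $X_j^*$ is within $1/j$ of $\mathbf X_{1/j}$ in the first $j$ pseudometrics of $\mathcal R_\varepsilon$. Then $X_j^*\to\mathbf X$ weakly in $\mathcal R$, and weakly in $\mathcal R_\varepsilon$ if $\mathbf X$ is $\varepsilon$-tame. ∎

## A Symbolic index

| Object | Meaning | Ref. |
|---|---|---|
| $\mathcal E$, $\Omega_\varepsilon$ | smooth forms on the target, rough forms on the source | Sec. 1.1 |
| $P_\lambda$, $K_\lambda$ | mollifier and its chain homotopy | Eq. (2.1) |
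| $\mathcal P_w^k$, $\mathcal Q_w^k$ | polynomial forms, a complement of the exact ones | Sec. 2.3 |
| $D$, $h$ | differential and homotopy on series | Sec. 2.4 |
| $\gamma_{w,k}$ | order $w\alpha-sk$ | Sec. 3 |
| $\mathcal R$, $\mathcal R_\varepsilon$ | rough maps, tame rough maps | Def. 3.1 |
| $\varepsilon_*$ | least positive order in degrees below $m$ | Eq. (3.2) |
| $\mathcal S$ | closure of the smooth maps in $\mathcal R_\varepsilon$ | Sec. 7.2 |
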